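# Invariant distributions for critical circle maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a $C^\infty$ circle homeomorphism with irrational rotation number and a single critical point, which is non-flat. De Faria, Guarino and Nussenzveig showed that every $f$-invariant distribution of order at most $1$ is a multiple of the invariant measure, and conjectured the same in all orders. We prove that the conjecture fails for every such map: the space of invariant distributions is always infinite-dimensional. If $f$ is real-analytic, these distributions are, up to one dimension, the only obstructions to solving the cohomological equation analytically. Neither result needs an arithmetic condition.

## 1. Introduction

A circle homeomorphism with irrational rotation number preserves exactly one probability measure. When the map $f$ is smooth, one can ask whether it preserves any other *distribution*, that is, a continuous functional $T$ on $C^\infty(S^1)$ with $\langle T,u\circ f\rangle=\langle T,u\rangle$ for all $u$. By the Hahn–Banach theorem,
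$$\bigcap_{T\ \mathrm{invariant}}\ker T=\overline{\{u\circ f-u:\ u\in C^\infty(S^1)\}}. \tag{1.1}$$
The map is *distributionally uniquely ergodic* if its invariant distributions are the multiples of its invariant measure.

Avila and Kocsard [AK] proved that all $C^\infty$ circle diffeomorphisms with irrational rotation number have this property. Navas and Triestino [NT] treated distributions of order $1$ in low regularity. De Faria, Guarino and Nussenzveig [dFGN] extended the latter result to multicritical circle maps by means of automorphic measures, a theory continued in [GY]. They conjectured that $C^\infty$ multicritical circle maps are distributionally uniquely ergodic.

In this paper a *critical circle map* is an orientation-preserving $C^\infty$ circle homeomorphism with exactly one critical point, which has finite (necessarily odd) order $d\ge3$.

**Theorem A.** *For every critical circle map with irrational rotation number, the space of invariant distributions is infinite-dimensional.*

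Thus, among smooth minimal circle maps with at most one critical point, assumed non-flat, distributional unique ergodicity characterizes the diffeomorphisms. Lifting to finite covers gives counterexamples to the conjecture with any number of critical points. We do not treat general multicritical maps, and we obtain no bound on the least order of the new distributions, which is at least $2$ by [dFGN].

### 1.1. Applications

For area-preserving flows on surfaces [Fo] and for horocycle flows [FF], invariant distributions are the complete obstructions to solving the cohomological equation. The estimate behind Theorem A gives a result of this kind that is free of small divisors.

**Theorem B.** *Let $f$ be a real-analytic critical circle map, with lift $F$ and irrational translation number $\alpha$. If a real-analytic function $\phi$ is annihilated by all invariant distributions, then*
$$\phi=u\circ f-u+\sigma\,(F-\mathrm{Id}-\alpha)$$
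*for some real-analytic $u$ and some $\sigma\in\mathbb R$.*

**Corollary C.** *For $f$ as in Theorem B and real-analytic $\phi$, every $C^\infty$ solution of $u\circ f-u=\phi$ is real-analytic.*

Both statements fail for rotations by sufficiently Liouville angles.

### 1.2. The method

In a suitable chart, the Taylor series of $u\circ f$ at the critical point is a series in $z^d$. We show that this symmetry survives in the closure (1.1). To do so we study Birkhoff sums along complex inverse branches. Up to smaller terms, their imaginary part at a real point $x$ equals their imaginary part at a non-real point of modulus at most $|x|$. With a Poisson formula weighted by a high power of $|z|$, this gives a contraction. The argument needs a Schwarz lemma with no loss in the constants (Proposition 3.4). Rational functions with poles on the imaginary axis then violate the symmetry.

The passage to negative Schwarzian derivative and the use of asymptotically holomorphic extensions follow ideas of Graczyk, Sands and Świątek [GSS1, GSS2]; see [GdM] for circle maps. Proposition 4.6 is a form of the complex bounds of Yampolsky [Ya] and de Faria and de Melo [dFdM], reproved here for our extension.

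Section 2 recalls the real bounds. Sections 3 and 4 construct and estimate the inverse branches. Section 5 proves an a priori estimate for the cohomological equation, and Section 6 deduces the theorems.

## 2. Critical circle maps

Fix $f$ as in Theorem A, with critical point $c$, critical value $v=f(c)$ and invariant measure $\mu$. By [Yo], $f$ is topologically conjugate to a rotation. The symbols $C$, $\lesssim$, $\asymp$ involve constants depending only on $f$ and on explicitly fixed parameters, and $\kappa$ denotes such a constant in $(0,1)$. Points and radii are taken small, and levels $m$ large, in terms of $f$.

### 2.1. Combinatorics

Let $q_{m+1}=a_mq_m+q_{m-1}$ be the return times, and put
$$c_m=f^{q_m}(c),\qquad b_m=f^{-q_m}(c),\qquad e_m=f^{q_m-q_{m-1}}(c).$$
Let $I_m$ be the closed arc from $c$ to $c_m$, and let $\alpha_m=\mu(I_m)$, so that $\alpha_{m-1}=a_m\alpha_m+\alpha_{m+1}$.

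Near $c$ we use a coordinate with $c=0$. The *position* $\hat x$ of $x$ is the signed measure of the arc from $c$ to $x$. If $c_m>0$, the points $c_{m-1},b_m,c_m,b_{m-1},e_m$ have positions
$$-\alpha_{m-1},\quad-\alpha_m,\quad\alpha_m,\quad\alpha_{m-1},\quad\alpha_{m-1}+\alpha_m .$$
The other sign is symmetric.

Let $T_m\ni c$ be the open arc from $c_{m-1}$ to $e_m$. It contains no $f^i(c)$ with $1\le i<q_m$. Let $K_m\subset T_m$ be the open arc from $c_m$ to $e_m$.

The *records* are the points $f^k(c)$ with $k=q_{m-1}+jq_m$ and $0\le j<a_m$. They are the successive closest returns to $c$ from each side, and they cut $I_{m-1}\setminus I_{m+1}$ into the arcs $f^k(I_m)$. For $x\ne c$, let $x^-=f^{k(x)}(c)$ be the first point of the forward orbit of $c$ strictly between $c$ and $x$. It is a record.

### 2.2. Real bounds

Let $\mathcal P_m$ be the dynamical partition formed by the arcs $f^i(I_m)$, $0\le i<q_{m+1}$, and $f^i(I_{m+1})$, $0\le i<q_m$. We use the bounds of Herman and Świątek in the following form; see [dFG, Chapters 6 and 8], [EdF] and [EdFG, Lemma 3.1].

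**Theorem 2.1.** *There is $\lambda\in(0,1)$ such that the following hold.*

1. *Adjacent atoms of $\mathcal P_m$ are comparable, and $|f^{q_{m-1}}(I_m)|\asymp|I_m|$. An atom of $\mathcal P_{m+2}$ is shorter, by the factor $\lambda$, than the atom of $\mathcal P_m$ containing it.*
2. *$|f^{q_m}(x)-x|\asymp|x-f^{-q_m}(x)|$ for all $x$.*
3. *$Df^{q_m}\lesssim1$ on $S^1$, and $Df^i\lesssim|f^i(I_m)|/|I_m|$ on $I_m$ for $i\le q_{m+1}$.*

The following consequences are used throughout.

- **(R1)** $|I_m|\asymp|I_{m+1}|\asymp|b_m|\asymp|I_m\setminus I_{m+2}|$.
- **(R2)** $|f^{-q_m}(J)|\gtrsim|J|$ for every arc $J$.
- **(R3)** For fixed $j$, an arc of measure $\alpha_m$ within $\mu$-distance $j\alpha_m$ of $c$, $c_{m-1}$ or $b_{m-1}$ has length $\asymp|I_m|$.
- **(R4)** An arc of measure at most $3\alpha_{m+L}$, $L\ge0$, that meets $I_m\cup I_{m+1}$ has length $\lesssim\lambda^{L/2}|I_m|$. There is $\gamma>0$ such that every arc of measure at most $3\alpha_m$ has length $\lesssim|I_m|^\gamma$.

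For (R3), use item 2 to compare the arc with $I_m$ or $f^{\pm q_{m-1}}(I_m)$. For (R4), note that an arc of measure at most $3\alpha_k$ meets at most five atoms of $\mathcal P_{k-1}$.

Let $n(r)$ be the largest $n$ with $[-r,r]\subset I_n\cup I_{n+1}$. Then $|I_{n(r)}|\asymp r$.

## 3. Inverse branches in the complex domain

### 3.1. Projective charts

**Lemma 3.1.** *The circle has a smooth atlas with Möbius transition maps in which the Schwarzian derivative $Sf$ is negative off $c$. The atlas contains charts centred at $c$ and $v$ in which $f(z)=z^d$. If $f$ is analytic, these two charts can be taken analytic.*

*Proof.* Choose a smooth coordinate in which $f(x)=v+x^d$ near $0$, analytic near $c$ and $v$ if $f$ is. Put $\mathcal TQ=Sf+1+(Df)^2\,Q\circ f$, with values in $[-\infty,\infty)$. Then
$$\mathcal T^j0(x)=\sum_{i<j}\big(Sf(f^ix)+1\big)Df^i(x)^2 .$$
Let $x\in I$, where $I$ is $I_m$ or $I_{m+1}$, and let $j\ge1$ be at most the return time of $I$ to $I_m\cup I_{m+1}$. The function $Sf$ is bounded above and equals $-(d^2-1)/(2x^2)$ near $0$. As in [EdFG, Lemma 4.1], Theorem 2.1 gives
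$$\mathcal T^j0(x)\le|I|^{-2}\Big(-1+C\sum_{i<j}|f^i(I)|^2\Big)<0$$
for large $m$. Fix such an $m$. Splitting orbits at their returns shows that $\mathcal T^j0<0$ on $I_m\cup I_{m+1}$ for all $j\ge1$. Every point enters this set in bounded time, so $Q=\sup_{j\ge0}\mathcal T^j0$ is a finite maximum. It is continuous, vanishes near $c$, and satisfies $\mathcal TQ\le Q$.

Approximate $Q$ uniformly by a smooth $Q_1$ that is zero near $c$ and constant near $v$. Let $\psi$ be a chart centred at $v$ with $S\psi=Q_1$, and put $\zeta=(\psi\circ f)^{1/d}$. Since $\zeta(x)=\mathrm{const}\cdot x(1+O(x^d))$, we have $S\zeta(0)=0$. A further small change therefore makes $Q_1=S\zeta$ near $c$. We still have $Sf+(Df)^2Q_1\circ f-Q_1<0$. The increasing local solutions of $S\psi=Q_1$ form the required atlas. ∎

From now on we use these charts. Complexifying them embeds $S^1$ in a thin annulus $\mathbb A$. Its upper half $\mathbb A^+$ carries the hyperbolic metric $|dz|/\operatorname{Im}z$. Let $y$ be a smooth function comparable to $\operatorname{Im}z$ in each chart.

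Fix a smooth extension of $f$ to $\mathbb A$ that commutes with conjugation, equals $z^d$ near $c$, and is *asymptotically holomorphic*: $\bar\partial f$ vanishes to infinite order on $S^1$.

For $t\in S^1$, let $g_t$ be the inverse branch with $g_t(t)=f^{-1}(t)$, defined on a closed upper half-neighbourhood of $t$ of fixed size. For $t$ near $v$ it is the $d$-th root, with values in
$$\Sigma^+=\{0\le\arg z\le\pi/d\}\ \text{ if } t\ge v,\qquad \Sigma^-=\{\pi-\pi/d\le\arg z\le\pi\}\ \text{ if } t<v.$$
We call these the *root branches*, and all others *regular*. The two root branches differ by a $d$-th root of unity. All values near $c$ of any branch lie in $\Sigma^+\cup\Sigma^-$.

Write $t_k=f^{-k}(t)$, $g_t^k=g_{t_{k-1}}\circ\dots\circ g_t$ and $z_k=g_t^k(z)$. The base point $t$ is $c$ unless stated otherwise. The map $g_t^k$ is unchanged as $t$ moves in an arc containing no $f^i(c)$ with $1\le i\le k$.

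The letter $s$ always denotes a point $f^l(c)$ with $l\ge1$, and we put $G_s=g_s^l$. Thus $G_s(s)=c$.

### 3.2. Schwarz lemmas

Double bars denote hyperbolic norms, and $\nabla d$ is the covariant Hessian.

**Lemma 3.2.** *Along any orbit, $\|dg_t^k\|\le1$, $\|\nabla dg_t^k\|\lesssim1$ and $\|\bar\partial g_t^k\|\lesssim\max_{i<k}y(z_i)$.*

*Proof.* A root branch $g$ is a holomorphic self-map of the upper half-plane $\mathbb H$. The Schwarz–Pick inequalities give $\|dg\|\le1$ and $\|\nabla dg\|\lesssim1-\|dg\|$.

For a regular branch and a real point $x$, composition with a real Möbius map gives $g(x+w)=w+\frac16Sg(x)w^3+O(|w|^4)$. The corresponding estimates hold for derivatives, and $Sg\gtrsim1$. Evaluating at $w=iy$, we get $1-\|dg\|\asymp y^2$, $\|\nabla dg\|\lesssim y^2$ and $\|\bar\partial g\|\lesssim y^3$.

Let $\lambda_i$ be $\|dg\|$ at $z_i$. The claims follow from the chain rule and the inequality $\sum_i(1-\lambda_i)\lambda_0\cdots\lambda_{i-1}\le1$. ∎

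For a short arc $J$, let $\theta(z,J)=\int_J\operatorname{Im}\frac{1}{x-z}\,dx$ be the angle it subtends at $z$. This does not depend on the chart. Let $D(J)$ be the closed upper half-disc over $J$, which is where $\theta\ge\pi/2$. Put $D_r=D([-r,r])$.

**Lemma 3.3.** *(a) If $t\in\operatorname{int}J$ and $v\notin\operatorname{int}J$, then $\theta(g_t(z),f^{-1}J)\ge\theta(z,J)$. In particular $g_t(D(J))\subset D(f^{-1}J)$.*

*(b) Fix $\Lambda>1$. If $J\subset[0,\infty)$ contains a subinterval of $[r/\Lambda,\Lambda r]$ of length $r/\Lambda$, and $z\in\Sigma^+\cap D_{\Lambda r}$, then $\theta(z,J)-\theta(z^d,J^d)\gtrsim\operatorname{Im}z/r$.*

*Proof.* For a regular branch, the increase of the angle is the integral over $J$ of the imaginary part of
$$\frac1{z-x}-\frac{g'(x)}{g(z)-g(x)} .$$
This function is $C^1$ and is real for real $z$. Its $z$-derivative at $z=x$ is $Sg(x)/6>0$. So its imaginary part is nonnegative.

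For a root branch, the increase is the integral of
$$h(z,x)=\operatorname{Im}\Big[\frac1{x-z}-\frac{d\,x^{d-1}}{x^d-z^d}\Big].$$
For $x>0$ this is harmonic in $z$ near $\Sigma^+$. It vanishes on the real axis and at infinity, and is positive on the other boundary ray. Hence it is positive inside. By Hopf's lemma and the expansion at $0$, the function $h/\operatorname{Im}z$ is continuous and positive on all of $\Sigma^+$. Homogeneity gives (b). ∎

For $t\in S^1$, let $J_r(t)$ be the arc that extends from $t$ by measure $\mu[-r,0]$ to the left and $\mu[0,r]$ to the right. Put $B_r(t)=D(J_r(t))$. Then $f^{-1}J_r(t)=J_r(t_1)$ and $B_r(c)=D_r$.

**Proposition 3.4 (Invariant discs).** *For all $t$ and all small $r$, $g_t(B_r(t))\subset B_r(t_1)$.*

*Proof.* By Lemma 3.3 we may assume that $v\in\operatorname{int}J_r(t)$, and by symmetry that $t\ge v$. Then $J_r(t_1)=[-A,B]$ with $0<A\le r\le B$.

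Write $B/A=e^{2\ell}$ and $g_t(z)=\sqrt{AB}\,e^{u+i\varphi}$, where $0\le\varphi\le\pi/d$. The condition $z\in B_r(t)$ reads
$$\sinh du\le\sinh d\ell\,\cos d\varphi .$$
We must prove that $\sinh u\le\sinh\ell\cos\varphi$. This is clear if $u\le0$. Otherwise $u\le\ell$ and $d\varphi<\pi/2$. The function $\sinh(du)/\sinh^du$ is decreasing, and $\cos d\varphi\le\cos^d\varphi$. Therefore
$$\Big(\frac{\sinh u}{\sinh\ell}\Big)^d\le\frac{\sinh du}{\sinh d\ell}\le\cos d\varphi\le\cos^d\varphi .\qquad∎$$

So all orbits starting in $B_r(t)$ are defined, and $y(z_k)\lesssim r^\gamma$ along them by (R4). If $|s|\le r$, then $J_{Cr}(s)\supset[-r,r]$. Hence
$$|G_s|\le r\ \text{ on } B_r(s),\qquad\qquad |G_s(z)|\lesssim\max(|z|,|s|). \tag{3.1}$$
With Lemma 3.2 this gives a compactness principle:

**(N)** *If $r\to0$ and $|s|\lesssim r$, a subsequence of the maps $G_s(rz)/r$ converges locally uniformly on $\mathbb H$ to a holomorphic function.*

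## 4. Bounds for inverse branches

When $a_m$ is large, $f^{q_m}$ is almost parabolic. All estimates in this section are uniform in $a_m$.

### 4.1. Return maps

**Lemma 4.1.**

*(a) For fixed $\eta>0$, the derivative of $f^{1-q_m}$ is $\asymp|I_m|^{d-1}$ at points of $T_m$ at distance at least $\eta|I_m|$ from its ends.*

*(b) For each $\epsilon>0$ there is $\delta>0$ such that, for large $m$, the set $\{x\in T_m:|f^{-q_m}(x)-x|\le\delta|I_m|\}$ has length at most $\epsilon|I_m|$.*

*(c) Any Hausdorff limit, as $r\to0$, of the set of records rescaled by $r$ is countable.*

*(d) There is $j_0$ such that $|f^{-j_0q_m}(b_{m-1})|\le\kappa|f^{-j_0q_m}(c)|$ whenever $a_m>j_0$.*

*Proof.* Assume $c_m<0$. Let $\Gamma_m$ be $f^{1-q_m}$ on $T_m$, with domain rescaled by $|I_m|$ and range by $|I_m|^d$. Then $\Gamma_m(x)>x^d$. By Lemma 3.1, $\chi_m=(\Gamma_m')^{-1/2}$ is concave.

The arc $I_m$ lies well inside $T_m$, and its rescaled image has length $\asymp1$. Concavity then gives (a). It also shows that subsequences converge in $C^1$, on compact subsets of the limit interval, to maps $\Gamma\ge x^d$ with $\chi=(\Gamma')^{-1/2}$ concave.

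Call $x$ *fixed* if $\Gamma(x)=x^d$. The origin is not fixed. At a fixed point, $\chi(x)=(dx^{d-1})^{-1/2}$, and this function is strictly convex on each half-line. So there are at most four fixed points, which gives (b). It also gives (c), because the records of each level form an orbit segment of $f^{q_m}$.

We claim that fixed points $p'<0<p$ satisfy $|p'|<p$. Rescale so that $p'=-1$, and suppose $p\le1$. Since $\Gamma-x^d$ has a minimum at $-1$, concavity gives
$$\chi(x)\le d^{-1/2}\big(1+\tfrac{d-1}2(x+1)\big)\qquad\text{for } x\ge-1 .$$
Integrating $\chi^{-2}$ from $-1$ to $p$, we get
$$p^d+1\ge\frac{d(p+1)}{1+\frac{d-1}2(p+1)}\ge p+1 .$$
So $p=1$ and equality holds throughout, whence $\Gamma'(1)=1/d$. But $\Gamma'(1)=d$ at a fixed point. This proves the claim.

Suppose (d) fails. Take counterexamples with $j_0,m\to\infty$ and $\kappa\to1$, and pass to a limit. By (R3), the orbits of $c$ and $b_{m-1}$ under $f^{-q_m}$ stay in a compact part of the domain up to time $j_0$. The limiting orbits increase to fixed points $p>0$ and $p'<0$ with $|p'|\ge p$. This contradicts the claim. ∎

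**Lemma 4.2.** *Fix $\eta>0$. Let $J\subset T_m$ be at distance at least $\eta|I_m|$ from $c_m$, and let $z\in D(J)$ and $t\in T_m$. Then $|g_t^{q_m}(z)|\gtrsim|I_m|$. If $c_m$ separates $t$ from $J$, then $\operatorname{Im}g_t^{q_m}(z)\gtrsim|I_m|$.*

*Proof.* The point $z_{q_m-1}$ lies in $D(f^{1-q_m}J)$. By (R2), this arc is on one side of $v$, at distance $\gtrsim|I_m|^d$. The root branch belonging to the other side sends this half-disc to points making an angle at least $\pi/(2d)$ with the real axis. ∎

### 4.2. Strict contraction

**Lemma 4.3.** *For each $\eta>0$ there is $\kappa<1$ such that, for small $r$, the conditions*
$$|s|\le r/\eta,\qquad|J_{(1-\eta)r}(s)|\ge\eta r,\qquad z\in B_r(s),\qquad\operatorname{Im}z\ge\eta r$$
*imply $|G_s(z)|\le\kappa r$.*

*Proof.* Otherwise take a sequence with $r\to0$ and $|G_s(z)|/r\to1$. Let $m$ be the largest level with $J=J_r(s)\subset I_{m+1}\cup I_{m+2}$. Then $|I_m|\asymp r$. The arc $J'=f^{-q_m}J$ has length $\asymp r$ and lies at distance $\asymp r$ from $c$.

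Write $G_s=G_{s'}\circ g_s^{q_m}$, where $s'=f^{-q_m}(s)$. By (N), the rescaled factors $g_s^{q_m}$ and $G_{s'}$ converge along a subsequence to holomorphic maps $h_1$ and $h_2$.

By Lemma 3.3(a) and (R2), the half-discs over the two outer thirds of $J$ have images at distance $\gtrsim r$ from each other. So $h_1$ is nonconstant, and it maps $\mathbb H$ into $\mathbb H$. Lemma 3.3(b), applied to the last step of $g_s^{q_m}$, shows that $h_1$ sends the limit of $z/r$ into the interior of the limit of $B_r(s')/r$.

On this half-disc $|h_2|\le1$, with equality at that interior point. So $h_2$ is a constant of modulus $1$. But $|h_2|\le1-\eta$ on the limit of $B_{(1-\eta)r}(s')/r$, which has nonempty interior by (R2). ∎

**Proposition 4.4.** *If $x$ is real and $s$ lies strictly between $c$ and $x^-$, then $|G_s|\le\kappa|x|$ on the half-disc over the arc from $x^-$ to $x$.*

*Proof.* Say $x=r>0$. Put $k=k(x)$, and choose $m$ with $x^-\in I_{m-1}\setminus I_{m+1}$. Then $c_m<0$ and $|I_m|\asymp r$. The position of $x^-$ is $\tau=\alpha_{m+1}+i\alpha_m$, with $1\le i\le a_m$.

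Let $r'$ be the point at position $\alpha_m+\alpha_{m+3}$. The arc $f^{-q_m}(I_{m+1}\setminus I_{m+3})$ lies between $r'$ and $x^-$. So $r'\le\kappa r$ by (R1) and (R2). We first show that, for a suitable $\kappa$,
$$|J_{\kappa r}(t)|\gtrsim r\qquad\text{whenever }-\tau<\hat t<0 . \tag{4.1}$$
In positions, $J_{\kappa r}(t)$ contains $[\hat t,\hat t+\alpha_m]$. If $i\le j_0$, (R3) gives (4.1). If $i>j_0$, then $r\ge f^{-j_0q_m}(c)$, and Lemma 4.1(d) gives $\mu[-\kappa r,0]\ge\alpha_{m-1}-j_0\alpha_m$. So $J_{\kappa r}(t)$ contains an arc of measure $\alpha_m$ within $\mu$-distance $j_0\alpha_m$ of $b_{m-1}$. Again (R3) applies.

Now let $z\in D([x^-,x])\subset B_r(s)$, and follow its orbit with base point $s$. The first $k-1$ branches are real on $[s,x]$. So $z_{k-1}$ lies in a half-disc over an arc to the right of $v$, while $s_{k-1}<v$. Hence $\operatorname{Im}z_k\asymp|z_k|$. Also $z_k\in B_r(s_k)$ and $-\tau<\hat s_k<0$. Fix a small $\eta>0$. There are three cases.

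- If $|z_k|\ge\eta r$, apply (4.1) and Lemma 4.3 to $(s_k,z_k)$.
- If $|z_k|<\eta r$ and $s_k\ge c_m$, then $J_{r'}(s_k)\supset[-r',c_{m+3}]\supset[-\eta r,\eta r]$. So $|G_s(z)|\le r'$ by (3.1).
- If $|z_k|<\eta r$ and $s_k<c_m$, then $s_k\in K_m$, so $s=f^l(c)$ with $l>k+q_m$. Lemma 4.2 gives $\operatorname{Im}z_{k+q_m}\gtrsim r$, and the position of $s_{k+q_m}$ is still in $(-\tau,0)$. Apply (4.1) and Lemma 4.3 at this time. ∎

**Lemma 4.5.** *There is $\eta>0$ with the following property. Let $s\in I_m$, and let $x$ be a real point on the side of $c_m$ with $|x|\ge|e_m|-\eta|I_m|$. If $|z-x|\le\eta|x|$, then $|G_s(z)|\le\kappa|z|$.*

*Proof.* Say $x>0$. There are $\kappa_0<1$ and $\eta_0>0$ such that
$$|G_s|\le\kappa_0\xi\ \text{ on } D([\xi^-,\xi])\qquad\text{for all }\xi\ge e_m-\eta_0|I_m| . \tag{4.2}$$
Indeed, this is Proposition 4.4 unless $s=c_m=\xi^-$. In that case $|G_s|\le b_{m-1}$ on the half-disc, and (R3) applies.

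Suppose the lemma fails for $\kappa=(1+\kappa_0)/2$ along a sequence with $\eta\to0$ and $x\to0$. Rescale by $x$. We may assume that $G_s$ converges to a holomorphic map $h$, and that the records converge to a countable closed set $Z$.

Each real $\xi\notin Z$ near $1$ has a fixed half-neighbourhood on which eventually $|G_s|\le\kappa_0\xi+\epsilon$, for any given $\epsilon>0$. This follows from (4.2) applied at a slightly larger point. As $h$ is bounded near $1$ and $Z$ is countable, the maximum principle gives $\limsup_{w\to1}|h(w)|\le\kappa_0$.

Take a small half-disc centred at $1$ whose endpoints are not in $Z$. Eventually $|G_s|\le(\kappa_0+\kappa)/2$ on its whole boundary. Since $G_s$ is an open map in the interior, the same bound holds inside. This is a contradiction. ∎

**Proposition 4.6.** *For all small $z$ and $s$, $|G_s(z)|\lesssim|s|$.*

*Proof.* We first show that
$$|G_s(z)|\le\max(\kappa|z|,C|s|)\qquad\text{if $z$ is in the sector on the side of } s . \tag{4.3}$$
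By (3.1) we may assume that $|s|/|z|$ is small. If $z$ makes a small angle with the real axis, use Lemma 4.5. Otherwise use Lemma 4.3 with $r=(1+\delta)|z|$. By (R4), its hypotheses hold, with $\eta$ independent of $\delta$, once $|s|/|z|$ is small in terms of $\delta$. Choosing $\delta$ small proves (4.3).

Now follow the base point $c$. We have
$$|z_{q_{m+1}}|=|G_{s'}(z_{q_{m-1}})|,\qquad s'=f^{a_mq_m}(c), \tag{4.4}$$
and $z_{q_{m-1}}$ is in the sector on the side of $s'$. So $|z_{q_{m+1}}|\le\max(\kappa|z_{q_{m-1}}|,C|I_m|)$.

If $s\in I_m\setminus I_{m+2}$, the first $q_{m-1}$ steps of $G_s$ are those of $c$. Apply the last inequality $p$ times, and apply (3.1) to the initial and final parts of the orbit. This gives, for every $p$ and all small $z,s$,
$$|G_s(z)|\le\max(C\kappa^p|z|,\,C_p|s|).$$
Choose $p$ with $C\kappa^p|I_{m-1}|\le|I_{m+1}|$ for all $m$, and insert this bound in (4.4). By induction, $|z_{q_m}|/|I_m|$ is bounded. Applying (3.1) to the steps after time $q_{m-1}$ finishes the proof. ∎

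### 4.3. Almost parabolic passages

For given $m$, write $z^{(j)}=g_c^{\,q_{m-1}+jq_m}(z)$. By Proposition 4.6, $|z^{(j)}|\lesssim|I_m|$ for $0\le j\le a_m$. For constants $0<\eta'\le\eta/10$, define the *core*
$$\mathcal C_m=\{z:\ \operatorname{Re}z\in K_m,\ \operatorname{dist}(\operatorname{Re}z,\partial K_m)\ge\eta|I_m|,\ 0\le\operatorname{Im}z\le\eta'|I_m|\}.$$

**Lemma 4.7.** *We have $\sum_{j\le a_m}\operatorname{Im}z^{(j)}\lesssim|I_m|$. For suitable $\eta$ and $\eta'$, all but boundedly many $z^{(j)}$ lie in $\mathcal C_m$.*

*Proof.* Say $c_m>0$. Then $z^{(j)}\in\Sigma^+$, and $z^{(j+1)}=g(z^{(j)})$, where $g=g_t^{q_m}$ for $t\in K_m$.

Let $E_j$ be the arc from position $\alpha_{m-1}-j\alpha_m$ to $e_m$. For $j<a_m$ we have $E_j\subset\overline{K_m}$ and $f^{-q_m}E_j\subset E_{j+1}$. Moreover, $f^{-q_m}E_j$ contains an arc of measure $\alpha_m$ adjacent to $b_{m-1}$. By Lemma 3.3 and (R3),
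$$\theta(z^{(j+1)},E_{j+1})-\theta(z^{(j)},E_j)\gtrsim\operatorname{Im}z^{(j+1)}/|I_m| .$$
Summing gives the first claim.

Call a point *low* if its imaginary part is at most $\eta'|I_m|$. Only boundedly many $z^{(j)}$ are not low. So it suffices to bound the number of non-core points in a run of consecutive low points. Choose $\eta$ small, and then $\eta'$ much smaller. For a low point $w\in\Sigma^+$ there are four cases.

- If $\operatorname{Re}w\le c_m-\eta|I_m|$, then $g(w)$ is not low, by Lemma 4.2.
- If $|\operatorname{Re}w-c_m|\le\eta|I_m|$, then $|g(w)|\lesssim\eta^{1/d}|I_m|$ by Lemma 4.1(a). So $g(w)$ is not low, or falls under the first case.
- If $w\in\mathcal C_m$, then $g(w)\in D([0,b_{m-1}])$. So $\operatorname{Re}g(w)<e_m-\eta|I_m|$ by (R3).
- If $\operatorname{Re}w\ge e_m-\eta|I_m|$, then $|g(w)|\le\kappa|w|$ by Lemma 4.5.

Thus a run consists of boundedly many points of the fourth kind, then core points, then at most two more points. ∎

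Put $\omega_\rho(z)=\rho\,(\rho+\operatorname{dist}(z,c))^{-2}$.

**Lemma 4.8.** *(a) If $|z|\le r\le\rho$ and $m\le n(r)+L$, then $\sum_{k<q_m}y(z_k)\,\omega_\rho(z_k)\le C_L$. In particular, $\sum_{k<q_m}y(z_k)\le C_L/r$.*

*(b) If $\gamma(\nu-1)>1$, then $\sum_{k\ge0}y(z_k)^\nu\le C_\nu|z|^{\gamma(\nu-1)-1}$, and the series converges uniformly.*

*Proof.* Let $n=n(r)$. By (R4), an arc $J$ of measure at most $3\alpha_n$ satisfies $|J|\lesssim\rho+\operatorname{dist}(J,c)$. Hence
$$|J|\sup_{D(J)}\omega_\rho\lesssim\int_J\omega_\rho,\qquad\text{while}\qquad\int_{S^1}\omega_\rho\lesssim1 .$$
Let $Y_m$ be the supremum of the sum in (a) over all base points $t\in T_m$ and all $z\in B_r(t)$. For $m\le n+1$, the arcs $J_r(t_k)$, $k<q_m$, overlap boundedly. So $Y_m\lesssim1$.

For $m\ge n+1$, split an orbit of length $q_{m+1}$ into an initial block of length $q_{m-1}$ and $a_m$ blocks of length $q_m$. The latter start at the points $z^{(j)}$, with base points in $T_m$.

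If $z^{(j)}\in\mathcal C_m$, then $\pi-\theta(z^{(j)},K_m)\lesssim\operatorname{Im}z^{(j)}/|I_m|$. By Lemma 3.3, the $k$-th point of that block lies in $D(f^{-k}K_m)$, at height $\lesssim|f^{-k}K_m|\operatorname{Im}z^{(j)}/|I_m|$. These arcs are disjoint for $k<q_m$. So the block contributes $\lesssim\operatorname{Im}z^{(j)}/|I_m|$. By Lemma 4.7, the $a_m$ blocks together contribute at most $C(1+Y_m)$. Thus $Y_{m+1}\le Y_{m-1}+C(1+Y_m)$, which proves (a).

For (b), apply the same bound on the $a_m$ blocks with $r=\rho=C|I_m|$. Over the times $q_{m-1}\le k<q_{m+1}$ we get $\sum y(z_k)\lesssim|I_m|^{-1}$. Proposition 3.4 gives $y(z_k)\lesssim|I_m|^\gamma$ at these times. Sum over $m>n(|z|)$, and use (a) for the earlier times. ∎

## 5. An a priori estimate

### 5.1. Statement

Let $N$ be a large integer and $\beta=N+\frac12$. Fix $\nu$ with $\gamma(\nu-1)\ge\beta+2d+3$. Let $\phi=u\circ f-u$, where $u\in C^\infty$ and $u(v)=0$. Let $P$ be the Taylor polynomial of degree $N$ of $u\circ f$ at $c$. It is a real polynomial in $z^d$, and $P(0)=0$.

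Fix a scale $\rho$. Let $\Omega_\rho$ be the union of $D_\rho$ and the images of the branches $g_t$. Let $\tilde\phi$ be a continuous extension of $\phi$ to $\Omega_\rho$ that differs by $O(y^\nu)$ from an asymptotically holomorphic extension. For $z\in D_\rho$, define
$$\Psi_m(z)=\operatorname{Im}\Big[\sum_{k<q_m}\tilde\phi(z_k)+P(z_{q_m})-P(z)\Big].$$
The polynomial $P$ takes the same value on both root branches. Hence $\Psi_m$ vanishes on $K_m$, and
$$\Psi_{m+1}(z)=\Psi_{m-1}(z)+\sum_{j<a_m}\Psi_m(z^{(j)}). \tag{5.1}$$
The following hypothesis expresses that $\Psi_m$ is almost harmonic. Here $L$ is an integer and $\mathcal E\ge0$.

**(S)** *For $r\le\rho$ and $|m-n(r)|\le L$, there is a continuous function $\Theta$ on $D_r$, vanishing on $K_m$, such that $0\le\Theta\le\mathcal E(r/\rho)^\beta$ and both $\Theta+\Psi_m$ and $\Theta-\Psi_m$ are subharmonic.*

By the maximum principle, (S) implies that $\Psi_m$ is within $\mathcal E(r/\rho)^\beta$ of a harmonic function on $D_r$.

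**Theorem 5.1.** *There are $L,\delta,C>0$, depending only on $f$, such that the following holds for all large $\beta$ and all small $\rho$, with thresholds depending only on $f$. Assume (S), and let*
$$\mathcal B=\sup_{D_\rho}\Big|\operatorname{Im}\sum_{k<q_{n(\rho)+L}}\tilde\phi(z_k)\Big| .$$
*Then, for all $m\ge n(\rho)+L$, we have $|z_{q_m}|\le\delta\rho/2$ for all small $z$, and*
$$\sup_{|z|\le\delta\rho}|P|\le C(\mathcal B+\mathcal E),\qquad\sup_{D_{\delta\rho}}|\Psi_m|\le C2^{-\beta}(\mathcal B+\mathcal E).$$

The point is that no norm of $u$ appears on the right-hand sides.

### 5.2. Two lemmas

Put $W_m^\circ(z)=\sup_{s\in I_m}|G_s(z)|$ and $W_m(z)=\max(|z|,W_m^\circ(z))$. Both decrease when $m$ is replaced by $m+2$.

**Lemma 5.2.**

*(a) $W_m^\circ\lesssim|I_m|\lesssim W_m$.*

*(b) Let $k=q_{m-1}+jq_m$ with $j<a_m$. Then $W_m(z^{(j)})$ is the supremum of $|G_s(z)|$ over $s\in f^k(I_m)$, and $W_m^\circ(z^{(j)})$ is the same supremum with $s=f^k(c)$ omitted. In particular $W_m(z^{(j)})\le W_{m-1}^\circ(z)$.*

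*(c) $W_m$ is uniformly Lipschitz on the upper $\eta'|I_m|$-neighbourhood of $\mathcal C_m$.*

*Proof.* Part (a) follows from Proposition 4.6 and Lemma 4.2. Part (b) holds because, for $s\in f^k(I_m)$, the first $k$ steps along $s$ are those along $c$. When $s=f^k(c)$, the last step may differ by a root of unity.

For (c), let $z$ be in that neighbourhood. Lemmas 3.3 and 4.1(a) give $\operatorname{Im}z_{q_m-1}\lesssim|I_m|^{d-1}\operatorname{Im}z$. Lemma 4.2 gives $\operatorname{Im}z_{q_m}\asymp|I_m|$. So $z\mapsto z_{q_m}$ is Lipschitz by Lemma 3.2. Each $|G_s(z)|$, $s\in I_m$, is either $|z_{q_m}|$ or the modulus of a hyperbolic contraction of $z_{q_m}$ with values of size $\lesssim|I_m|$. These functions are therefore uniformly Lipschitz. ∎

**Lemma 5.3.** *Let $A$ be continuous on $D_1$, with $A(z)=O(|z|^\beta)$. Suppose that, for every $r\le1$, $A$ is within $\epsilon r^\beta$ of a continuous function on $D_r$ that is harmonic in the interior. Suppose also that $|A+\operatorname{Im}P|\le\mathcal A$ for a real polynomial $P$ of degree at most $N$. Put*
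$$A^*(x)=\frac{|A(x)|}{|x|^\beta},\qquad A_0(z)=\frac1\pi\int_{-1}^1\operatorname{Im}\Big[\frac{z^{N+1}}{x^{N+1}(x-z)}\Big]A(x)\,dx .$$
*Then, on $D_{1/2}$,*
$$|A-A_0|\le C(\mathcal A+8^\beta\epsilon)|z|^\beta,\qquad|A_0|\le C\beta\,(\sup A^*)\,|z|^\beta .$$
*On the rays $\arg z=\pi/d$ and $\arg z=\pi-\pi/d$,*
$$|A_0(z)|\le C|z|^\beta\int_{-1}^1\frac{A^*(x)\,|z|^{1/2}}{|x|^{1/2}(|x|+|z|)}\,dx . \tag{5.2}$$

*Proof.* Write $z=|z|e^{i\varphi}$. The kernel, multiplied by $|x|^\beta$, is bounded by
$$|z|^\beta\,\Big|\frac zx\Big|^{1/2}\Big(\frac{|\sin(N+1)\varphi|}{|x-z|}+\frac{\operatorname{Im}z}{|x-z|^2}\Big).$$
Together with $|\sin(N+1)\varphi|\le\min(1,(N+1)\sin\varphi)$, this gives both bounds on $A_0$.

The function $A_0$ is the Poisson integral of $A|_{[-1,1]}$ minus the imaginary part of a real polynomial of degree at most $N$. So $B=A-A_0$ vanishes on $(-1,1)$, and $B=O(|z|^\beta)$. Let $\operatorname{Im}\sum_jp_j(r)z^j$, with $p_j(r)$ real, be the harmonic function on $D_r$ with the boundary values of $B$. It is within $2\epsilon r^\beta$ of $B$. Therefore
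$$|p_j(r)-p_j(r/2)|\le C\epsilon\,2^jr^{\beta-j}.$$

For $j\le N$ we have $p_j(r)\to0$ as $r\to0$. Summing towards $0$ gives $|p_j(r)|\le C2^\beta\epsilon r^{\beta-j}$.

For $j>N$ we have $|p_j(1)|\le C\mathcal A$, since the Poisson integral is bounded by $\mathcal A$. Summing from $1$ gives $|p_j(r)|\le C\mathcal A+C2^\beta\epsilon r^{\beta-j}$ for dyadic $r$.

Now choose a dyadic $r$ with $r/4\le|z|\le r/2$, and sum over $j$. ∎

### 5.3. Proof of Theorem 5.1

Extend $u$ asymptotically holomorphically, and put $U=u\circ f-P$. Then $U(z)=O(|z|^{N+1})$. Telescoping gives
$$\Psi_m(z)=\operatorname{Im}\big[U(z)-U(z_{q_m})\big]+O\Big(\sum_{k<q_m}y(z_k)^\nu\Big).$$
By Lemma 4.8(b) and Proposition 4.6, $\Psi_m$ converges uniformly to a continuous function $A$. Moreover $\Psi_m=O(W_m^\beta)$ uniformly in $m$, and $A=O(|z|^\beta)$. These constants depend on $u$, and we use them only to know that the norms below are finite.

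Measure lengths in units of $\rho$. Let $N_m(r)$ be the supremum of $|\Psi_m|$ on $\{W_m\le r\}$, taken to be zero if this set is empty. Put
$$\mathcal N=\sup_{m,\ r\le1/4}\frac{N_m(r)}{r^\beta},\qquad\mathcal D=\sup_{D_{1/2}}\frac{|A|}{|z|^\beta},\qquad\mathcal X=\sup_{[-1,1]}A^*,\qquad\mathcal A=\sup_{D_1}|A+\operatorname{Im}P| .$$
Let $\mathcal M$ be defined like $\mathcal D$, but on the two rays of Lemma 5.3. We write $E$ for any quantity bounded by $C^\beta(\mathcal A+\mathcal E)$. The symbol $o(1)$ refers to $\beta\to\infty$. In Steps 1–6, (S) is used only for $|m-n(r)|\le L_1$, where $L_1$ is a constant.

**Step 1: sums over a passage.** Let $r\le1/3$. We claim that, summing over any set of indices $j<a_m$ with $W_m(z^{(j)})\le r$,
$$\sum_j|\Psi_m(z^{(j)})|\le C\beta\big(N_m((1+1/\beta)r)+Er^\beta\big). \tag{5.3}$$
By Lemma 4.7 we need only consider core points $w=z^{(j)}$. By Lemma 5.2(c), there is $h\asymp|I_m|/\beta$ such that $W_m\le(1+1/\beta)r$ on the half-disc of radius $h$ centred at $\operatorname{Re}w$, provided $\operatorname{Im}w\le h/2$.

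Take $\Theta$ from (S) on $D_{2|w|}$. The subharmonic functions $\Theta\pm\Psi_m$ vanish on the diameter of the small half-disc. Hence
$$|\Psi_m(w)|\le C\,\frac{\operatorname{Im}w}{h}\big(N_m((1+1/\beta)r)+Er^\beta\big).$$
This is trivially true when $\operatorname{Im}w>h/2$. Summing with Lemma 4.7 gives (5.3).

**Step 2: tails.** Suppose $z\in D_1$, $W_m^\circ(z)\le r\le1/5$ and $|I_m|\lesssim r$. Expand $A-\Psi_m$ by (5.1). By Lemma 5.2, the terms of $\Psi_{m+2i+2}-\Psi_{m+2i}$ have weights at most $\min(r,C|I_{m+2i}|)$. These bounds decrease geometrically, so (5.3) gives
$$|A(z)-\Psi_m(z)|\le C\beta(\mathcal N+E)r^\beta . \tag{5.4}$$

**Step 3: bounding $\mathcal N$.** Fix $r\le1/4$. Let $m^*$ be the first level beyond which the upper bound in Lemma 5.2(a) is at most $r/4$. For $m\ge m^*$ and $r'\le1/3$, (5.4) gives
$$N_m(r')\le\mathcal Dr'^\beta+C\beta(\mathcal N+E)(r/4)^\beta .$$
For smaller $m$, (5.1) and (5.3) give
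$$N_m(r')\le N_{m+2}(r')+C\beta\big(N_{m+1}((1+1/\beta)r')+Er'^\beta\big).$$
By Lemma 5.2(a), $N_m(r)=0$ unless $m\ge m^*-C$. So we need to iterate this only boundedly many times. We obtain $\mathcal N\le\beta^C(\mathcal D+4^{-\beta}\mathcal N+E)$. For large $\beta$, therefore,
$$\mathcal N\le\beta^C\mathcal D+E . \tag{5.5}$$

**Step 4: the Poisson formula.** Choose $L_1$ so large that $W_m^\circ\le r/16$ for $m=n(r)+L_1$. By (5.4) and (S), Lemma 5.3 applies with $\epsilon=C\beta16^{-\beta}(\mathcal N+E)+\mathcal E$. Hence, on $D_{1/2}$,
$$|A-A_0|\le(C\beta2^{-\beta}\mathcal N+E)|z|^\beta . \tag{5.6}$$
So $\mathcal D\le C\beta\mathcal X+C\beta2^{-\beta}\mathcal N+E$. With (5.5), this gives
$$\mathcal N+\mathcal D\le\beta^C\mathcal X+E . \tag{5.7}$$

**Step 5: the real axis.** Let $x$ be real, with $0<|x|\le1/5$. Write $k=k(x)=q_{m-1}+jq_m$ with $j<a_m$, and put $x'=f^{-k}(x)$.

The points $x_0,\dots,x_{k-1}$ are real. The point $x_k=x^{(j)}$ lies on one of the two rays, and $|x_k|=|x'|\le|x|$. Also $P(x_k)=P(x')$ is real. So the part of (5.1) before time $k$ vanishes, and
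$$A(x)-A(x_k)=(A-\Psi_{m+1})(x)+\sum_{j<i<a_m}\Psi_m(x^{(i)})-(A-\Psi_m)(x_k).$$
By Lemma 5.2(b), the weights $W_{m+1}^\circ(x)$, $W_m(x^{(i)})$ for $i>j$, and $W_m^\circ(x_k)$ involve only points $s$ strictly between $c$ and $x^-$. By Proposition 4.4 they are all at most $\kappa|x|$. Thus (5.3), (5.4) and (5.7) give
$$A^*(x)\le\mathcal M\,|x'/x|^\beta+o(1)\mathcal X+E . \tag{5.8}$$
For $1/5\le|x|\le1$, we simply have $A^*(x)\le5^\beta\mathcal A\le E$.

**Step 6: closing the estimate.** If $x^-=c_m$ for some $m$, then $x'=f^{-q_m}(x)$ and $x\in\overline{K_m}$. Otherwise $x^-\in I_{m-1}\setminus I_{m+1}$ for some $m$, with $x^-\neq c_{m-1}$, and $x$ lies beyond $e_{m+1}$. In that case $|x'|\le|b_m|\le\kappa|x|$ by (R3).

Lemma 4.1(b) now shows the following. Given $\epsilon_0>0$, there is $\delta_0>0$ such that $|x'/x|\le1-\delta_0$ outside a proportion $\epsilon_0$ of each small dyadic interval. The kernel in (5.2) is $\lesssim2^{-|i|/2}/|x|$ on the range $|x|\asymp2^i|z|$. So the integral of $|x'/x|^\beta$ against it is at most $C(\epsilon_0+(1-\delta_0)^\beta)$.

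Fix $\epsilon_0$ small, and then take $\beta$ large. From (5.2) and (5.6)–(5.8),
$$\mathcal M\le\tfrac12\mathcal M+o(1)\mathcal X+E,\qquad\mathcal X\le\mathcal M+o(1)\mathcal X+E .$$
All these norms are finite, so $\mathcal X\le E$. By (5.7), there is $C_0\ge2$, depending only on $f$, such that
$$\mathcal N+\mathcal D\le C_0^\beta(\mathcal A+\mathcal E). \tag{5.9}$$

**Step 7: eliminating $\mathcal A$.** By (5.9), $|\operatorname{Im}P|\le2(\mathcal A+\mathcal E)$ on the disc of radius $1/C_0$. Since $P(0)=0$, it follows that $|P(z)|\le C|z|(\mathcal A+\mathcal E)$ on the disc of half that radius.

Let $\delta$ be small. Choose $L\ge L_1$ so that $W_m^\circ\le\delta/2$ for all $m\ge n(\rho)+L$. For $m=n(\rho)+L$ and $z\in D_1$,
$$A(z)+\operatorname{Im}P(z)=\operatorname{Im}\sum_{k<q_m}\tilde\phi(z_k)+\operatorname{Im}P(z_{q_m})+(A-\Psi_m)(z).$$
By (5.4) and (5.9),
$$\mathcal A\le\mathcal B+\big(C\delta+(C\delta)^\beta\big)(\mathcal A+\mathcal E).$$
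For $\delta$ small, independently of $\beta$, this gives $\mathcal A+\mathcal E\le2(\mathcal B+\mathcal E)$. The bound on $P$ follows. Finally, $|\Psi_m|\le\mathcal N\delta^\beta$ on $D_\delta$ for every $m\ge n(\rho)+L$, and (5.9) gives the bound on $\Psi_m$. ∎

## 6. Proofs of the main theorems

### 6.1. Almost harmonic sums

**Lemma 6.1.** *Let $r$ be small in terms of $\nu$ and $L$, and let $m\le n(r)+L$. Suppose that, for all $z\in D_r$ and $k<q_m$, real functions $\psi_k$ satisfy*
$$|\nabla\psi_k|+|\nabla^2\psi_k|\le M,\qquad|\Delta\psi_k|\le My^\nu$$
*at $z_k$, in the charts. Then both $\Theta\pm\sum_{k<q_m}\psi_k(z_k)$ are subharmonic, where*
$$\Theta=C_{\nu,L}\,\frac Mr\sum_{k<q_m}y(z_k)^\nu .$$

*Proof.* We use the hyperbolic Laplacian. Define $h_k=\psi_k+h_{k+1}\circ g_{t_k}$, with $h_{q_m}=0$. By Lemmas 3.2 and 4.8(a), at $z_k$ we have
$$\|dh_k\|+\|\nabla dh_k\|\lesssim M\sum_{i<q_m} y(z_i)\le C_LM/r .$$
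Each branch $g$ is holomorphic or asymptotically holomorphic. Hence
$$\Delta(h\circ g)=\|\partial g\|^2(\Delta h)\circ g+O\big(y^\nu(\|dh\|+\|\nabla dh\|)\big).$$
Let $\Lambda_k$ be the product of $\|\partial g\|^2$ over the first $k$ steps. By induction,
$$|\Delta h_0|\le C_{\nu,L}\frac Mr\sum_k\Lambda_k\,y(z_k)^\nu .$$
Now repeat the computation with $\psi_k=y^\nu$. The norms of the tails are at most $C_\nu\sum_i y(z_i)^\nu$, which tends to $0$ with $r$. Also $\Delta y^\nu\ge y^\nu$ near $S^1$. Therefore
$$\Delta\sum_ky(z_k)^\nu\ge\tfrac12\sum_k\Lambda_k\,y(z_k)^\nu .\qquad∎$$

Given $\epsilon\in C^\infty(S^1)$, let $\tilde\epsilon=\sum_{j\le\nu+1}\epsilon^{(j)}(x)(iy)^j/j!$, in a holomorphic coordinate $x+iy\in\mathbb C/\mathbb Z$ that is real on $S^1$. As $\epsilon\to0$ in $C^\infty$, both $\|\tilde\epsilon\|_{C^2}$ and $\sup y^{-\nu}|\Delta\tilde\epsilon|$ tend to zero.

### 6.2. Proof of Theorem A

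Suppose the space of invariant distributions has dimension less than $p$. Constants may now depend on $p$. For a unit vector $\tau\in\mathbb R^p$, put
$$\Phi_\tau(z)=\sum_{j=1}^p\frac{\tau_j}{z^2+(j+1)^2}.$$
Let $\chi$ be a cut-off supported in the chart at $c$ and equal to $1$ near $c$. For each $\rho$, there is $\tau$ such that $\phi_0(x)=\chi(x)\Phi_\tau(x/\rho)$ is annihilated by all invariant distributions. By (1.1), there are smooth coboundaries $\phi=\phi_0+\epsilon$ with $\epsilon$ arbitrarily small in $C^\infty$.

Fix $\beta$. Extend $\chi$ asymptotically holomorphically, keeping it equal to $1$ near $c$, and put
$$\tilde\phi(z)=\chi(z)\Phi_\tau(z/\rho)+\tilde\epsilon(z).$$
The poles of $\Phi_\tau$ lie on the imaginary axis, away from $D_1\cup\Sigma^+\cup\Sigma^-$. On this set $|\Phi_\tau'(z)|\lesssim(1+|z|)^{-3}$. So, if $\epsilon$ is small enough, on $\Omega_\rho$ we have $|\tilde\epsilon|\le\rho$ and
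$$|\operatorname{Im}\tilde\phi|\lesssim y\,\omega_\rho,\qquad|\nabla\tilde\phi|+|\nabla^2\tilde\phi|\lesssim\rho^{-2},\qquad|\Delta\tilde\phi|\le C_\nu y^\nu .$$
By Lemma 4.8(a), $\mathcal B\lesssim1$.

We verify (S). Let $\Pi=\sup_{|z|\le\delta\rho}|P|$. The term $\operatorname{Im}P(z)$ is harmonic. The term $P(z_{q_m})$ is a polynomial in $z_{q_m-1}$, in the chart at $v$. For $r\le\rho$ and $|m-n(r)|\le L$ we have $|z_{q_m}|\lesssim\rho$. So Lemma 6.1 applies with $M=C_\beta\rho^{-2d}(1+\Pi)$. The resulting $\Theta$ vanishes on $K_m$. By Lemma 4.8(b) and the choice of $\nu$,
$$\Theta\le C_\beta(1+\Pi)\rho^{-2d}r^{\beta+2d+1}\le C_\beta(1+\Pi)\,\rho\,(r/\rho)^\beta .$$
Thus (S) holds with $\mathcal E=C_\beta\rho(1+\Pi)$.

Theorem 5.1 gives $\Pi\le C+C_\beta\rho(1+\Pi)$. For $\rho$ small in terms of $\beta$, we conclude that $\Pi\lesssim1$ and $\mathcal E\le1$. Therefore $|\Psi_m|\lesssim2^{-\beta}$ on $D_{\delta\rho}$, where $m=n(\rho)+L$.

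On the larger half-disc $D_{(p+2)\rho}$, consider
$$H(z)=\operatorname{Im}\Big[\sum_{1\le k<q_m}\tilde\phi(z_k)+P(z_{q_m})\Big].$$
The term $k=0$ is omitted, so $\tilde\phi$ is evaluated only on $\Omega_\rho$. By Lemma 4.8(a) and the bound $|z_{q_m}|\le\delta\rho/2$, we have $|H|\lesssim1$. By Lemma 6.1, $H$ is within $C_\beta\rho$ of a harmonic function. On $D_{\delta\rho}$,
$$H-\operatorname{Im}(P-\tilde\phi)=\Psi_m=O(2^{-\beta}).$$

Let $\beta\to\infty$, and let $\rho\to0$ sufficiently fast. Along a subsequence:

- $\Phi_\tau$ converges to a function $\Phi$ of the same form, with a unit coefficient vector;
- $P(\rho z)$ converges on $|z|<\delta$ to a holomorphic function $U$ of $z^d$, real on the real axis;
- $H(\rho z)$ converges to a harmonic function on the open upper half-disc of radius $p+2$, which equals $\operatorname{Im}(U-\Phi)$ near $0$.

It follows that $V=U-\Phi$ continues holomorphically from a neighbourhood of $0$ to that half-disc. By reflection, it also continues to the lower half-disc. With $\varpi=e^{2\pi i/d}$, near $0$ we have
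$$V(z)+\Phi(z)=V(\varpi z)+\Phi(\varpi z).$$
Since $d\ge3$ is odd, the ray $i\varpi\mathbb R_+$ is neither real nor imaginary. So the identity continues along the segment from $0$ to $(p+2)i$, and every term except $\Phi(z)$ is holomorphic there. But $\Phi$ has a pole on this segment. This contradiction proves Theorem A. ∎

### 6.3. Proof of Theorem B

Take the charts at $c$ and $v$ analytic. Let $\Xi\colon\mathbb A\to\mathbb C/\mathbb Z$ be an asymptotically holomorphic extension of the identity that commutes with conjugation and is holomorphic near $c$ and $v$. In Section 3, use the extension $\Xi^{-1}\circ f\circ\Xi$. Then all the maps $z\mapsto\Xi(z_k)$ are holomorphic. Fix a small $\rho$, and identify points with their images under $\Xi$.

By (1.1), there are coboundaries $\phi+\epsilon$ with $\epsilon$ arbitrarily small. Extend them by $\phi+\tilde\epsilon$, using the holomorphic extension of $\phi$ and the coordinate $\Xi$.

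Only the terms $\operatorname{Im}\tilde\epsilon(z_k)$ in $\Psi_m$ fail to be harmonic. So (S) holds with
$$\Theta=\epsilon'\sum_{k<q_m}(\operatorname{Im}\Xi(z_k))^\nu,$$
where, for each fixed $\beta$, $\epsilon'\to0$ as $\epsilon\to0$. By Lemma 4.8(b), we can make $\mathcal E\le1$. By Lemma 4.8(a), $\mathcal B$ is bounded independently of $\beta$.

Let $\beta\to\infty$, and let $\epsilon\to0$ sufficiently fast. By Theorem 5.1, a subsequence of the polynomials $P$ converges on $|z|<\delta\rho$ to a holomorphic function $U$. For every large $m$, the holomorphic function
$$\sum_{k<q_m}\phi(z_k)+U(z_{q_m})-U(z)$$
has zero imaginary part on the upper half of that disc. It is therefore constant. Restrict to real $z$ near $c$, and continue analytically. We find that
$$U\circ f^{q_m}-U-\sum_{i=1}^{q_m}\phi\circ f^i \tag{6.1}$$
is constant on any interval containing $b_m$ on which it is defined.

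Take $m$ large, and let $J$ be the interior of $I_m\cup I_{m+1}$. Then (6.1) is constant on $J$ for both $q_m$ and $q_{m+1}$. Off the orbit of $c$, these are the first return times to $J$. Consequently the analytic $1$-forms
$$d\Big(U\circ f^k-\sum_{i=1}^k\phi\circ f^i\Big)\qquad\text{on } f^{-k}(J),\quad k\ge0,$$
agree on overlaps. By minimality they define an analytic form $\vartheta$ on $S^1$, and $f^*\vartheta-\vartheta=d(\phi\circ f)$.

Write $\vartheta-d\phi=du+\sigma\,dx$, with $u$ analytic on $S^1$. Then $\phi=u\circ f-u+\sigma(F-\mathrm{Id})+\mathrm{const}$. Since $\int\phi\,d\mu=0$ and $\int(F-\mathrm{Id})\,d\mu=\alpha$, the constant is $-\sigma\alpha$. ∎

### 6.4. Proof of Corollary C

Let $u$ be a smooth solution. Then $\phi$ is annihilated by all invariant distributions, so Theorem B provides an analytic function $u_1$ and a number $\sigma$. The function $h=\sigma x+u_1-u$ on $\mathbb R$ satisfies $h\circ F-h=\sigma\alpha$. Hence $Dh=(Dh\circ f)\,Df$. So $Dh$ vanishes on the backward orbit of $c$, which is dense. Thus $h$ is constant, $\sigma=0$, and $u-u_1$ is constant. ∎

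## References

[AK] A. Avila and A. Kocsard, *Cohomological equations and invariant distributions for minimal circle diffeomorphisms*, Duke Math. J. **158** (2011), 501–536.

[EdF] G. Estevez and E. de Faria, *Real bounds and quasisymmetric rigidity of multicritical circle maps*, Trans. Amer. Math. Soc. **370** (2018), 5583–5616.

[EdFG] G. Estevez, E. de Faria and P. Guarino, *Beau bounds for multicritical circle maps*, Indag. Math. **29** (2018); arXiv:1611.00722.

[dFG] E. de Faria and P. Guarino, *Dynamics of Circle Mappings*, 33º Colóquio Brasileiro de Matemática, IMPA, 2021.

[dFGN] E. de Faria, P. Guarino and B. Nussenzveig, *Automorphic measures and invariant distributions for circle dynamics*, arXiv:2306.13524.

[dFdM] E. de Faria and W. de Melo, *Rigidity of critical circle mappings II*, J. Amer. Math. Soc. **13** (2000), 343–370.

[FF] L. Flaminio and G. Forni, *Invariant distributions and time averages for horocycle flows*, Duke Math. J. **119** (2003), 465–526.

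[Fo] G. Forni, *Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus*, Ann. of Math. **146** (1997), 295–344.

[GY] N. Goncharuk and M. Yampolsky, *Automorphic measures with negative exponents for multicritical circle maps*, arXiv:2404.03780.

[GSS1] J. Graczyk, D. Sands and G. Świątek, *La dérivée schwarzienne en dynamique unimodale*, C. R. Acad. Sci. Paris Sér. I **332** (2001), 329–332.

[GSS2] J. Graczyk, D. Sands and G. Świątek, *Decay of geometry for unimodal maps: negative Schwarzian case*, Ann. of Math. **161** (2005), 613–677.

[GdM] P. Guarino and W. de Melo, *Rigidity of smooth critical circle maps*, J. Eur. Math. Soc. **19** (2017), 1729–1783.

[NT] A. Navas and M. Triestino, *On the invariant distributions of $C^2$ circle diffeomorphisms of irrational rotation number*, Math. Z. **274** (2013), 315–321.

[Ya] M. Yampolsky, *Complex bounds for renormalization of critical circle maps*, Ergodic Theory Dynam. Systems **19** (1999), 227–257.

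[Yo] J.-C. Yoccoz, *Il n'y a pas de contre-exemple de Denjoy analytique*, C. R. Acad. Sci. Paris Sér. I **298** (1984), 141–144.
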